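\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage[margin=1.02in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,mathtools}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\vep}{\varepsilon}
\newcommand{\hO}{\widehat\Omega}
\newcommand{\hZ}{\widehat Z}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Capa}{Cap}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Optimal equidistribution of periodic points]{Optimal rate of equidistribution of saddle periodic points for automorphisms of compact K\"ahler manifolds}
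\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a holomorphic automorphism of a compact K\"ahler manifold having one dynamical degree strictly larger than the others. We prove that its saddle periodic points equidistribute exponentially fast. The exponent is an explicit function of three dynamical degrees, and it is optimal in every H\"older class. We do not assume that the action on cohomology is simple: we show that this is automatic. For a surface automorphism of entropy $h>0$, the error on $C^\alpha$ functions, $0<\alpha\leq2$, is $O(e^{-n(\alpha h/4-\vep)})$ for every $\vep>0$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

In many holomorphic dynamical systems, the periodic points of large period are distributed according to the measure of maximal entropy. This was proved by Lyubich \cite{Lyu83} on $\Pb^1$, by Bedford--Lyubich--Smillie \cite{BLS93} for H\'enon maps, by Briend--Duval \cite{BD99} on $\Pb^k$, by Cantat \cite{Can01} on projective K3 surfaces, and by Dinh--Sibony \cite{DS16} for H\'enon-type automorphisms of $\C^k$. Luo--Zhou \cite{LZ26a} recently proved it for automorphisms of compact K\"ahler manifolds with simple action on cohomology. They combine symbolic dynamics with the upper bound of Dinh--Nguyen--Vu \cite{DNV18} for the number of periodic points. In \cite{LZ26b} they extend the method to meromorphic maps, assuming that such a sharp upper bound holds and that an adapted measure of maximal entropy exists.

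These results give no speed of convergence. An exponential speed was obtained by de Th\'elin--Dinh--Kaufmann for endomorphisms of $\Pb^k$ \cite{dTDK24} and for H\'enon maps of $\C^2$ \cite{dTDK26}. To our knowledge, no speed was known for general automorphisms of compact K\"ahler manifolds, even on K3 surfaces. Here we find the optimal exponential speed, and we remove the simplicity assumption.
\medskip

Let $f$ be a holomorphic automorphism of a compact connected K\"ahler manifold $X$ of dimension $k$. Its dynamical degree $d_q$ is the spectral radius of $f^*$ on $H^{q,q}(X,\C)$.

\begin{definition}
We say that $f$ has a \emph{dominant dynamical degree} if $d:=d_p>\max_{q\ne p}d_q$ for some $p$. Then $1\leq p\leq k-1$, and we put
\[
a:=\log\frac{d}{d_{p-1}},\qquad b:=\log\frac{d}{d_{p+1}},\qquad \kappa:=\frac{ab}{a+b},\qquad \delta:=\max\{d_{p-1},d_{p+1}\}.
\]
The action on cohomology is \emph{simple} if, in addition, $d$ is an algebraically simple eigenvalue of $f^*$ on $H^{p,p}(X,\C)$ and the only eigenvalue of modulus $d$.
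\end{definition}

Our first result shows that the additional condition always holds.

\begin{theorem}\label{thm:simple}
Assume that $f$ has a dominant dynamical degree $d$. Then $d$ is an algebraically simple eigenvalue of $f^*$ on $H^*(X,\C)$, and all other eigenvalues have modulus at most $\sqrt{d\delta}$.
\end{theorem}

So the Green currents $T^\pm$ and the equilibrium probability measure $\mu=T^+\wedge T^-$ of Dinh--Sibony \cite{DS10} are available. Let $P_n$ be the set of isolated fixed points of $f^n$, counted with multiplicities. Let $SP_n^p\subset P_n$ consist of the points at which $Df^n$ has $p$ eigenvalues of modulus $>1$ and $k-p$ eigenvalues of modulus $<1$. The main result is as follows.

\begin{theorem}\label{thm:main}
Assume that $f$ has a dominant dynamical degree. For $\alpha>0$, put
\[
\gamma(\alpha):=\tfrac12\min\{\alpha\kappa,\,a,\,b\}.
\]
For every $\vep>0$ there is $C>0$ such that
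\begin{equation}\label{eq:main}
\Big|d^{-n}\sum_{z\in Q_n}\varphi(z)-\int_X\varphi\,d\mu\Big|\leq C\|\varphi\|_{C^\alpha}\,e^{-(\gamma(\alpha)-\vep)n}
\end{equation}
for all $n\geq1$, all $\varphi\in C^\alpha(X)$ and all $Q_n$ with $SP_n^p\subset Q_n\subset P_n$. In particular,
\[
\#Q_n=d^n+O\big(e^{\vep n}(d\delta)^{n/2}\big).
\]
\end{theorem}

One may take for $Q_n$ the set $P_n$, with or without multiplicities, or the set of all saddle points. Note that $\gamma(\alpha)=\alpha\kappa/2$ for $\alpha\leq1$ and $\gamma(\alpha)=\min\{a,b\}/2$ for $\alpha\geq2$. We also control the multipliers.

\begin{theorem}\label{thm:mult}
Assume that $f$ has a dominant dynamical degree. Let $0\leq\sigma<1$ and $\vep>0$. At all points of $P_n$, with $O(d^ne^{-((1-\sigma)\kappa-\vep)n})$ exceptions counted with multiplicities, $Df^n$ has $p$ eigenvalues of modulus $>e^{\sigma an/2}$ and $k-p$ eigenvalues of modulus $<e^{-\sigma bn/2}$.
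\end{theorem}

On a surface with entropy $h>0$ we have $a=b=\log d=h$, which gives the next statement.

\begin{corollary}
Let $f$ be an automorphism of a compact K\"ahler surface with topological entropy $h>0$. Let $Q_n$ be either $P_n$ or the set of its saddle points. For $0<\alpha\leq2$ and $\vep>0$,
\[
\Big|e^{-nh}\sum_{z\in Q_n}\varphi(z)-\int_X\varphi\,d\mu\Big|\leq C\|\varphi\|_{C^\alpha}\,e^{-(\alpha h/4-\vep)n}.
\]
Moreover, only $O(e^{(h/2+\vep)n})$ points of $P_n$ are not saddles.
\end{corollary}

\begin{remark}\label{rmk:sharp}
The exponent $\gamma(\alpha)$ is optimal as a general bound; see Section~\ref{sec:sharp}. When $k=2p$, in particular for surfaces, there is an automorphism of a torus for which it cannot be increased for any $\alpha$. For arbitrary $k,p,\alpha$, it cannot be multiplied by a constant larger than $1$. The bound in Theorem~\ref{thm:simple} is attained as well. The hypothesis on the degrees cannot simply be dropped: the product of any automorphism with a translation of infinite order on an elliptic curve has no periodic point. We do not know whether the exponent in Theorem~\ref{thm:mult} is optimal.
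\end{remark}

The proof uses neither symbolic dynamics nor Pesin theory. As in \cite{DS16,DNV18}, we intersect the graph of $f^n$ with the diagonal of $X\times X$. We smooth the diagonal at the scale $r=e^{-n^2}$. This costs only a factor $|\log r|$, and at this scale closing an orbit is elementary. The main step is to show that the points which fail a finite-time hyperbolicity test form a set of small Bedford--Taylor capacity \cite{BT82}. Their volume is small for cohomological reasons, and a recursion on the length of the orbit upgrades volume to capacity. Capacity then bounds both the number of non-saddle points and the contribution of non-isolated periodic points.

The use of mixed degrees to produce hyperbolicity goes back to de Th\'elin \cite{dT08}. Our test is in the spirit of the criteria of Ma\~n\'e \cite{Man77} and Lewowicz \cite{Lew80}. Theorem~\ref{thm:simple} comes from the Hodge index theorem, applied on blow-ups of $X\times X$. For earlier uses of inequalities between intersection numbers in the study of degree growth, see \cite{BFJ08,Xie24} and the recent work of Hu \cite{Hu26}, from which the bound $\#P_n=O(d^n)$ is deduced in \cite{LZ26b}. We use \cite{LZ26a} only to identify the limit measure with $\mu$.
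\medskip

Section~\ref{sec:auto} collects facts on dynamical degrees and on the diagonal. Section~\ref{sec:simple} proves Theorem~\ref{thm:simple}. Section~\ref{sec:cap} contains the capacity estimate. Theorems~\ref{thm:main} and~\ref{thm:mult} are proved in Section~\ref{sec:main}, and optimality in Section~\ref{sec:sharp}.

\section{Dynamical degrees and the diagonal}\label{sec:auto}

From now on, $f$ has a dominant dynamical degree. The letters $C,c$ denote positive constants independent of $n$. We write $A_n\preceq B_n$ if $A_n\leq C_\vep e^{\vep n}B_n$ for every $\vep>0$. We normalize $dd^c=\frac i\pi\partial\bar\partial$. Inequalities between forms refer to strong positivity. Thus $\pm A\leq A'$ and $\pm B\leq B'$ imply $\pm A\wedge B\leq A'\wedge B'$.

\subsection{Dynamical degrees}
Fix a K\"ahler form $\omega$, and put $\omega_i:=(f^i)^*\omega$ for $i\in\Z$ and $\deg_q(n):=\int_X\omega_n^q\wedge\omega^{k-q}$. We use three known facts.
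\begin{enumerate}
\item[(F1)] We have $\deg_q(n)^{1/n}\to d_q$ and $d_q(f^{-1})=d_{k-q}$. The function $q\mapsto\log d_q$ is concave \cite{Gro90,DS10}. Hence $d_q\leq de^{-a(p-q)}$ for $q\leq p$, and $d_q\leq de^{-b(q-p)}$ for $q\geq p$.
\item[(F2)] The spectral radius of $f^*$ on $H^{q,q'}(X,\C)$ is at most $\sqrt{d_qd_{q'}}$ \cite{Din05}.
\item[(F3)] Let $\alpha_1,\dots,\alpha_{N-2}$ be closed semipositive $(1,1)$-forms on a compact connected K\"ahler manifold of dimension $N$. Then the quadratic form $\xi\mapsto\int\xi^2\wedge\alpha_1\wedge\dots\wedge\alpha_{N-2}$ on real $(1,1)$-classes has at most one positive eigenvalue. For K\"ahler forms this is the mixed Hodge index theorem \cite{Gro90,DN06}, and the general case follows by taking limits.
\end{enumerate}

We follow orbits during the time interval $[-s_n,t_n]$, where
\[
s_n:=\Big\lfloor\frac{\kappa n}{b}\Big\rfloor,\qquad t_n:=n-s_n=\Big\lceil\frac{\kappa n}{a}\Big\rceil .
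\]
These intervals increase with $n$. Put $\beta_n:=\sum_{-s_n\leq i\leq t_n}\omega_i$. For $-b/2<\lambda<a/2$, put
\[
\kappa_\lambda:=\kappa\min\{1-2\lambda/a,\ 1+2\lambda/b\}\leq\kappa .
\]
Only $\lambda=0$ is needed for Theorem~\ref{thm:main}.

\begin{lemma}\label{lem:mixed}
Let $-s_n\leq i_1,\dots,i_k\leq t_n$ and $I:=\int_X\omega_{i_1}\wedge\dots\wedge\omega_{i_k}$. Then $I\preceq d^n$. If at least $p+1$ of the indices are $\geq0$, or at least $k-p+1$ are $\leq0$, then
\[
e^{-2\lambda(i_1+\dots+i_k)}I\preceq e^{-2\lambda(pt_n-(k-p)s_n)}\,d^ne^{-\kappa_\lambda n}.
\]
These bounds are uniform in the indices. In particular,
\begin{equation}\label{eq:mixed}
\int_X\beta_n^k\preceq d^n,\qquad \int_X\omega\wedge\beta_n^{k-1}\preceq d^ne^{-\kappa n}.
\end{equation}
\end{lemma}

\begin{proof}
Order the indices increasingly. For $-s_n<j\leq t_n$, let $q(j)$ be the number of indices $\geq j$. Write the integrand as $(f^{i_1})^*\big(\omega\wedge(f^{i_2-i_1})^*(\omega\wedge\cdots)\big)$ and compute in cohomology. The norm of $(f^m)^*$ on $H^{q,q}$ is at most $C(m+1)^Cd_q^m$, and $d_0=d_k=1$. Hence $I\preceq\prod_jd_{q(j)}\leq d^n$.

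Next, $i_1+\dots+i_k-(pt_n-(k-p)s_n)=\sum_j(q(j)-p)$, so we must bound $\prod_jd_{q(j)}e^{-2\lambda(q(j)-p)}$. By (F1), each factor is at most $d$. In the first case $q(j)>p$ for the $s_n$ values $j\leq0$, and each of these factors is at most $de^{-(b+2\lambda)}$. In the second case $q(j)<p$ for the $t_n$ values $j\geq1$, and each of these factors is at most $de^{-(a-2\lambda)}$. This proves the second bound. If one index equals $0$, then one of the two cases occurs, which gives \eqref{eq:mixed}.
\end{proof}

\subsection{Smoothing the diagonal}
Let $Z:=X\times X$, with diagonal $\Delta$ and K\"ahler form $\Omega:=\omega(x)+\omega(y)$. Let $\pi\colon\hZ\to Z$ be the blow-up along $\Delta$, with exceptional divisor $E$. We identify forms and classes on $Z$ with their pull-backs.

Fix a finite atlas of $X$. In a chart with coordinates $z$, the diagonal is defined by $w:=z(x)-z(y)=0$. A partition of unity gives a smooth function $\rho\geq0$ on $Z$, vanishing exactly on $\Delta$, which near each point of $\Delta$ is the squared norm of $w$ for a smooth Hermitian metric on the trivial bundle of rank $k$. Put $u:=\frac12\log\rho$. On $\hZ$ we have $dd^cu=[E]-\theta$, where $\theta$ is smooth and $-\theta$ restricts to a Fubini--Study form on each fibre of $E\to\Delta$. After multiplying $\omega$ by a large constant, the form
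\[
\hO:=\Omega-\theta
\]
is K\"ahler on $\hZ$. It equals $\Omega+dd^cu$ outside $E$.

Recall that a non-vanishing holomorphic section $\mathbf s$ of a Hermitian bundle, with Chern connection $\nabla$ and curvature $\mathcal R$, satisfies
\begin{equation}\label{eq:curv}
\partial\bar\partial\log|\mathbf s|^2(v,\bar v)=\frac{|\mathbf s|^2|\nabla_v\mathbf s|^2-|\langle\nabla_v\mathbf s,\mathbf s\rangle|^2}{|\mathbf s|^4}-\frac{\langle \mathcal R(v,\bar v)\mathbf s,\mathbf s\rangle}{|\mathbf s|^2}.
\end{equation}
Apply this to $\mathbf s=(w,\sqrt r)$ for small $r>0$. The first term is at least $r|\nabla_vw|^2/(\rho+r)^2$, and $\nabla w=dw+O(|w|)$. Enlarging $\omega$ again, we get
\begin{equation}\label{eq:rho}
\Omega+dd^c\log(\rho+r)\geq0\ \text{ on }Z,\qquad \Omega+dd^c\log(\rho+r)\geq cr^{-1}|dw|^2\ \text{ on }\{\rho\leq2r\}.
\end{equation}

Let $c_i$ be Chern forms of $X$, pulled back by the first projection, and put
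\[
\eta:=\sum_{i=0}^{k-1}(-\theta)^{k-1-i}\wedge c_i .
\]
This closed form has integral $1$ on each fibre of $E\to\Delta$. The key formula for blow-ups \cite[Proposition~6.7]{Ful98} states that
\begin{equation}\label{eq:key}
\pi^*\{\Delta\}=\{E\}\smile\{\eta\}.
\end{equation}
It holds in the K\"ahler case too: both sides have the same push-forward to $Z$ and the same restriction $\{c_k\}$ to $E$, and these two data determine a class on $\hZ$.

Fix a smooth convex non-decreasing function $\Phi$ which is constant on $(-\infty,-2]$ and equal to the identity on $[-1,\infty)$. For $0<r<1/2$, define
\[
u_r:=\log r+\Phi(u-\log r),\qquad \Omega_r:=\Omega+dd^cu_r,\qquad \Delta_r:=(\theta+dd^cu_r)\wedge\eta=(\Omega_r-\hO)\wedge\eta .
\]
The function $u_r$ is smooth on $Z$ and satisfies $|u_r|\leq C|\log r|$. It equals $u$ on $\{u\geq\log r-1\}$ and decreases to $u$ as $r\to0$. We have $\Omega_r\geq0$, since $0\leq\Phi'\leq1$. The form $\Delta_r$ is smooth on $\hZ$ and supported in $\{u\leq\log r-1\}$. Let $H_\xi$ denote the harmonic form in a class $\xi$ on $Z$. By \eqref{eq:key} and the $dd^c$-lemma, $\theta\wedge\eta-H_{\{\Delta\}}=dd^cU$ with $U$ smooth on $\hZ$. With $U_r:=U+u_r\eta$, we obtain
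\begin{equation}\label{eq:thom}
\Delta_r=H_{\{\Delta\}}+dd^cU_r,\qquad \pm U_r\leq C|\log r|\,\hO^{k-1},\qquad \pm\Delta_r\leq C(\Omega_r+\hO)^k .
\end{equation}

Finally, $\Omega_r$ is cohomologous to $\Omega$ and tends to $\hO$ outside $\Delta$. By Fatou's lemma, the integral of a product of closed semipositive forms and of pull-backs of $\hO$, taken outside the preimages of $\Delta$, can only increase when $\hO$ is replaced by $\Omega$. We refer to this as the \emph{Fatou bound}.

\section{Simplicity of the action on cohomology}\label{sec:simple}

Let $m\in\{n,n+1,n+2\}$. Consider the automorphisms $\phi_1(x,y):=(f^n(x),y)$ and $\phi_2(x,y):=(x,f^m(y))$ of $Z$. By Hironaka's theorem, there is a K\"ahler modification $Y\to Z$ on which they lift to holomorphic bimeromorphic maps $\hat\phi_1,\hat\phi_2\colon Y\to\hZ$. For classes $\xi,\zeta$ on $\hZ$, put
\[
\langle\xi,\zeta\rangle:=\int_Y\hat\phi_1^*\xi\smile\hat\phi_2^*\zeta .
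\]
Let $N:=\langle\hO^k,\hO^k\rangle$ and $N':=\langle\hO^{k+1},\hO^{k-1}\rangle+\langle\hO^{k-1},\hO^{k+1}\rangle$. By the Fatou bound,
\[
\langle\hO^i,\hO^{2k-i}\rangle\leq\int_Z\big(\omega_n(x)+\omega(y)\big)^i\wedge\big(\omega(x)+\omega_m(y)\big)^{2k-i}\leq C\sum_q\deg_q(n)\deg_{q+k-i}(m).
\]
Therefore $N\preceq d^{2n}$ and $N'\preceq(d\delta)^n$. Let $\mathcal A$ be the space of real homogeneous polynomials of degree $k$ in $\{\Omega\}$ and $\{E\}$. The pairing has almost rank one on $\mathcal A$.

\begin{lemma}\label{lem:rank}
For fixed $\xi,\xi',\zeta,\zeta'\in\mathcal A$, we have $|\langle\xi,\zeta\rangle\langle\xi',\zeta'\rangle-\langle\xi,\zeta'\rangle\langle\xi',\zeta\rangle|\leq CNN'$.
\end{lemma}

\begin{proof}
Let $\alpha_0:=\hO$ and $\alpha_1:=\hO+\Omega$. The classes of $\alpha_0^{k-i}\wedge\alpha_1^i$, $0\leq i\leq k$, span $\mathcal A$. Their pairings $g_{ij}$ lie in $[N,CN]$. For $i,j<k$, apply (F3) on $Y$ to the product
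\[
\hat\phi_1^*(\alpha_0^{k-1-i}\wedge\alpha_1^i)\wedge\hat\phi_2^*(\alpha_0^{k-1-j}\wedge\alpha_1^j).
\]
The Gram matrix of $\hat\phi_1^*\alpha_0,\hat\phi_1^*\alpha_1,\hat\phi_2^*\alpha_0,\hat\phi_2^*\alpha_1$ then has at most one positive eigenvalue. It has the form
\[
\begin{pmatrix}0&M\\M^{T}&0\end{pmatrix}+O(N'),\qquad M:=\begin{pmatrix}g_{ij}&g_{i,j+1}\\g_{i+1,j}&g_{i+1,j+1}\end{pmatrix}.
\]
The eigenvalues of the first summand are the singular values of $M$ and their opposites. So the smaller singular value of $M$ is $O(N')$, and $\det M=O(NN')$. Equivalently,
\[
\log\frac{g_{ij}\,g_{i+1,j+1}}{g_{i+1,j}\,g_{i,j+1}}=O(N'/N).
\]
Summing over rectangles shows that every $2\times2$ minor of $(g_{ij})$ is $O(NN')$. The lemma follows by multilinearity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:simple}]
Put $D_n:=\binom kp\deg_p(n)=d^ne^{o(n)}$, and let $L(f^n)$ be the Lefschetz number. Write $A\approx B$ for $|A-B|\preceq(d\delta)^n$. Pairings of classes coming from $Z$ can be computed on $Z$. This gives
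\begin{gather*}
\langle\Omega^k,\Omega^k\rangle=\sum_q\tbinom kq^2\deg_q(n)\deg_q(m)\approx D_nD_m,\\
\langle\Delta,\Omega^k\rangle=\langle\Omega^k,\Delta\rangle=\int_X(\omega+\omega_{n+m})^k\approx D_{n+m},\qquad \langle\Delta,\Delta\rangle=L(f^{n+m}).
\end{gather*}

We claim that $\{\Delta\}$ behaves like an element of $\mathcal A$. By \eqref{eq:key}, its pull-back is $\xi+\xi'$, where $\xi:=-(-\{E\})^k\in\mathcal A$ and $\xi':=\{E\}\smile\{\eta'\}$ with $\pm\eta'\leq C\,\Omega\wedge\hO^{k-2}$. Let $\epsilon:=\{E\}\smile\{\Omega\wedge\hO^{k-2}\}\in\mathcal A$. Since $\hat\phi_1^*E$ is an effective divisor, every fixed real $(k,k)$-class $\zeta$ satisfies
\[
|\langle\xi',\zeta\rangle|\leq C\langle\epsilon,\hO^k\rangle .
\]
The positive closed current $\pi_*([E]\wedge\hO^{k-2})$ has bidimension $(k+1,k+1)$ and is supported on $\Delta$, so it vanishes. Hence $\pi_*\epsilon=0$, and the projection formula gives $\langle\epsilon,\Omega^k\rangle=0$. Lemma~\ref{lem:rank} now yields $\langle\epsilon,\hO^k\rangle\langle\Omega^k,\Omega^k\rangle\leq CNN'$. Thus $\langle\xi',\zeta\rangle\approx0$, and by symmetry $\langle\zeta,\xi'\rangle\approx0$.

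Apply Lemma~\ref{lem:rank} to the pair $(\xi,\Omega^k)$ in both variables. We obtain
\begin{equation}\label{eq:lef}
\Big|\frac{L(f^{n+m})D_nD_m}{D_{n+m}^2}-1\Big|\preceq(\delta/d)^n .
\end{equation}
Compare \eqref{eq:lef} for $(n,n+2)$ and for $(n+1,n+1)$. It follows that the second differences of $x_n:=\log(d^{-n}D_n)$ are $\preceq(\delta/d)^n$ in absolute value. Since $x_n=o(n)$, summing twice shows that $x_n$ has a finite limit $x_\infty$, with $|x_n-x_\infty|\preceq(\delta/d)^n$. Now \eqref{eq:lef} with $m=n,n+1$ gives $|L(f^n)-d^n|\preceq(d\delta)^{n/2}$.

By (F2), the eigenvalues outside $H^{p,p}$ have modulus at most $\sqrt{d\delta}$. Hence the eigenvalues $\lambda_i$ on $H^{p,p}$, repeated with multiplicity, satisfy $|\sum_i\lambda_i^n-d^n|\preceq(d\delta)^{n/2}$. So the rational function $\sum_i(1-\lambda_iz)^{-1}-(1-dz)^{-1}$ has no pole in $|z|<(d\delta)^{-1/2}$. This proves the theorem.
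\end{proof}

\section{Capacity of the non-hyperbolic set}\label{sec:cap}

\subsection{Capacity and cut-off functions}
For a K\"ahler form $\Theta$ and a Borel set $K\subset X$, let
\[
\Capa_\Theta(K):=\sup\Big\{\int_K(\Theta+dd^cg)^k:\ g\in C^\infty(X),\ 0\leq g\leq1,\ \Theta+dd^cg\geq0\Big\}.
\]
This is increasing in $\Theta$ and at most $\int_X\Theta^k$. Rescaling the potential gives
\begin{equation}\label{eq:cap}
0\leq\Theta'\leq A\Theta+dd^cg,\quad |g|\leq A\qquad\Longrightarrow\qquad\int_K\Theta'^k\leq(2A)^k\Capa_\Theta(K).
\end{equation}
We say that $\Theta$ \emph{controls} a smooth function $\chi\colon X\to[0,1]$ if $\pm dd^c\chi\leq\Theta$ and $d\chi\wedge d^c\chi\leq\Theta$. In that case
\begin{equation}\label{eq:power}
\pm dd^c\chi^{j}\leq j^2\chi^{j-2}\Theta\qquad(j\geq2).
\end{equation}
The first part of the next lemma is a Chern--Levine--Nirenberg inequality. The second part is a localized form of the submultiplicativity of degrees.

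\begin{lemma}\label{lem:cln}
Suppose that $\Theta$ controls $\chi$.
\begin{enumerate}
\item We have $\Capa_\Theta(\{\chi=1\})\leq C\int_X\chi^2\Theta^k$.
\item Suppose also that $\Theta\geq\omega$. Let $R$ be a product of $k-q$ K\"ahler forms, and let $\bar d_q:=\max_{i\leq q}d_i$. For integers $l\geq0$ and $2\leq N\leq2k+2-2q$,
\[
\int_X\chi^{N+2q}R\wedge(\omega_0+\dots+\omega_l)^q\leq C(l+1)^C\,\bar d_q^{\,l}\int_X\chi^NR\wedge\Theta^q .
\]
\end{enumerate}
The constants depend only on $f$ and $\omega$.
\end{lemma}

\begin{proof}
(1) For $g$ as in the definition of capacity, put $I_j:=\int\chi^{2j+2}(\Theta+dd^cg)^j\wedge\Theta^{k-j}$. Integration by parts and \eqref{eq:power} give $I_{j+1}\leq CI_j$. Hence $I_k\leq CI_0$.

(2) We use induction on $q$, the case $q=0$ being trivial. It suffices to treat one monomial $M=\omega_{i_1}\wedge\dots\wedge\omega_{i_q}$ with indices in $[0,l]$. For $0\leq j\leq l+1$, let $M_j$ be the product of the factors with index $<j$, and let $q_j$ be the number of the other factors. Let $h_j$ be the harmonic form in the class of $\bigwedge_{i_\nu\geq j}\omega_{i_\nu-j}$, so that $h_{l+1}=1$. As in Lemma~\ref{lem:mixed}, $\|h_j\|_\infty\leq C(l+1)^C\bar d_q^{\,l-j}$ for $j\leq l$. The $dd^c$-lemma gives
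\[
\omega^{q_j-q_{j+1}}\wedge f^*h_{j+1}-h_j=dd^cv_j\qquad(0\leq j\leq l),
\]
with $v_j$ real, and $v_j=0$ if $q_j=0$. The left sides lie in a fixed finite-dimensional space, so $v_j$ can be chosen to satisfy the same bound as $h_j$. Pull back by $f^j$, multiply by $M_j$ and sum over $j$. The sum telescopes to
\[
M=h_0+dd^c\sum_{j=0}^lM_j\wedge(f^j)^*v_j .
\]
Now integrate by parts and use \eqref{eq:power}. Up to a factor $C(l+1)^C$, the integral $\int\chi^{N+2q}R\wedge M$ is at most
\[
\bar d_q^{\,l}\int\chi^NR\wedge\omega^q+\sum_{j=0}^l\bar d_q^{\,l-j}\int\chi^{N+2q-2}R\wedge\Theta\wedge(\omega_0+\dots+\omega_j)^{q-1}.
\]
The induction hypothesis, applied to $R\wedge\Theta$, completes the proof.
\end{proof}

The next definition concerns objects depending on $n$, with $C$ independent of $n$.

\begin{definition}
An \emph{$n$-tame form} is a smooth form $\Theta=A\beta_n+dd^cg$ with $\Theta\geq\beta_n$ and $A,|g|\leq n^C$. A smooth real function $h$ is \emph{$n$-tame} if $|h|\leq n^C$ and $\pm dd^ch\leq\Theta$ for an $n$-tame form $\Theta$.
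\end{definition}

If $|h|\leq A$ and $dd^ch\geq-A\beta_n$ with $A\leq n^C$, then $h$ is $n$-tame: take $\Theta=(2A+1)\beta_n+dd^ch$. If $h$ is $n$-tame, then so is the form $\beta_n+dd^ch^2+2\|h\|_\infty\Theta$, and this form dominates $2\,dh\wedge d^ch$. Two consequences follow. First, an $n$-tame function with values in $[0,1]$ is controlled by an $n$-tame form. Second, by the chain rule, $G(h_1,\dots,h_N)$ is $n$-tame if the $h_i$ are uniformly $n$-tame, and if $N$ and the $C^2$ norm of $G$ on the range are at most $n^C$.

\subsection{Finite-time hyperbolicity}
Fix $-b/2<\lambda<a/2$. For $m\geq0$, define
\[
\omega_m^-:=\sum_{i=-s_m}^0e^{-2\lambda i}\omega_i,\qquad \omega_m^+:=\sum_{i=0}^{t_m}e^{-2\lambda i}\omega_i,\qquad \tau_m:=1-\binom kp\frac{(\omega_m^-)^{k-p}\wedge(\omega_m^+)^p}{(\omega_m^-+\omega_m^+)^k}\in[0,1].
\]
For $A\geq1$, the \emph{non-hyperbolic set} is
\[
B_n^\lambda(A):=\{x\in X:\ \tau_m(x)\geq n^{-A}\text{ for all }0\leq m\leq n\}.
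\]
It increases with $A$.

\begin{lemma}\label{lem:tame}
The functions $\tau_m$, $0\leq m\leq n$, are uniformly $n$-tame.
\end{lemma}

\begin{proof}
For $j=1,\dots,k+1$, let $\ell_j:=\log\big((\omega_m^-+j\omega_m^+)^k/\omega^k\big)$. Then $|\ell_j|\leq Cn$. Give the bundle $\mathcal E:=\bigoplus_{-s_m\leq i\leq t_m}(f^i)^*TX$ the direct sum metric, with constant weights chosen so that $(Df^i)_i\colon TX\to\mathcal E$ induces $\omega_m^-+j\omega_m^+$. The $k$-th exterior power of this map is a non-vanishing holomorphic section of $\Lambda^k\mathcal E\otimes K_X$, with squared norm $e^{\ell_j}$. The curvature of this bundle is bounded by $C\beta_n$. By \eqref{eq:curv}, $dd^c\ell_j\geq-C\beta_n$, so $\ell_j$ is $n$-tame.

Since $0\leq\ell_j-\ell_1\leq k\log(k+1)$, the functions $e^{\ell_j-\ell_1}$ are $n$-tame. They are the values at $j=1,\dots,k+1$ of a polynomial of degree $k$ in which the coefficient of $j^p$ is $1-\tau_m$. So $1-\tau_m$ is a fixed linear combination of them.
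\end{proof}

For a tangent vector $v$, write $v_i:=e^{-\lambda i}Df^i(v)$.

\begin{lemma}\label{lem:window}
Let $n$ be large and $x\notin B^\lambda_n(2)$. There are $m\leq n$ and subspaces $\mathcal F^+,\mathcal F^-\subset T_xX$, of dimensions $p$ and $k-p$, with the following properties. For $v\ne0$, put $M^-(v):=\max_{-s_m\leq i\leq0}|v_i|$ and $M^+(v):=\max_{0\leq i\leq t_m}|v_i|$. Then
\begin{enumerate}
\item $2|v|<\max\{M^-(v),M^+(v)\}$;
\item $kM^-(v)<M^+(v)$ if $v\in\mathcal F^+$, and $kM^+(v)<M^-(v)$ if $v\in\mathcal F^-$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $m\leq n$ with $\tau_m(x)<n^{-2}$. Let $e_1,\dots,e_k\in(0,1)$ be the eigenvalues of $\omega_m^+$ with respect to $\omega_m^-+\omega_m^+$ at $x$. Then $\tau_m(x)$ is the probability that a sum of independent Bernoulli variables with means $e_l$ differs from $p$. Estimating the mean and the variance of this sum gives $|\sum e_l-p|\leq kn^{-2}$ and $\sum e_l(1-e_l)\leq k^2n^{-2}$. So $p$ of the $e_l$ are $1-O(n^{-2})$, and the others are $O(n^{-2})$.

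Let $\mathcal F^+$ and $\mathcal F^-$ be the corresponding sums of eigenspaces. They are orthogonal for both forms, and $\omega\leq\omega_m^\mp\leq Cn^{-2}\omega_m^\pm$ on $\mathcal F^\pm$. In particular, $\omega\leq Cn^{-2}(\omega_m^-+\omega_m^+)$ on $T_xX$. Both assertions follow, because the squared norm of $v$ for $\omega_m^\pm$ lies between $M^\pm(v)^2$ and $(n+1)M^\pm(v)^2$.
\end{proof}

\begin{lemma}\label{lem:index}
Let $n$ be large and $f^n(z)=z$. If the orbit of $z$ avoids $B_n^\lambda(2)$, then $D_zf^n$ has $p$ eigenvalues of modulus $>e^{\lambda n}$ and $k-p$ eigenvalues of modulus $<e^{\lambda n}$.
\end{lemma}

\begin{proof}
Suppose that $v$ is an eigenvector whose eigenvalue has modulus $e^{\lambda n}$. Then $i\mapsto|v_i|$ is periodic, and its maximum contradicts Lemma~\ref{lem:window}(1).

Let $E^u$ be the sum of the generalized eigenspaces for the eigenvalues of modulus $>e^{\lambda n}$, and suppose that $q:=\dim E^u>p$. Consider the linear forms $v\mapsto\xi(v_i)$ on $E^u$, where $i\leq0$ and $\xi$ is a covector at $f^i(z)$ of norm at most $1$. They span the dual space. They form a compact set, since $v_i\to0$ as $i\to-\infty$. Choose $q$ of them, at times $i_1\leq\dots\leq i_q\leq0$, whose determinant has maximal modulus. Let $v^1,\dots,v^q$ be the dual basis of $E^u$. By Cramer's rule,
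\[
|v^l_i|\leq1=|v^l_{i_l}|\qquad\text{for all }i\leq0 .
\]
Apply Lemma~\ref{lem:window} at $f^{j}(z)$, where $j:=i_1$. If $j+t_m\leq0$, then $v^1_j$ violates (1). Otherwise all the $i_l$ lie in $[j,j+t_m]$. Expanding any $v\in E^u$ in the dual basis then gives
\[
M^-(v_j)\leq\sum_l|v_{i_l}|\leq kM^+(v_j).
\]
But $Df^j(E^u)$ meets $\mathcal F^-$ nontrivially, for dimension reasons. This contradicts (2), so $\dim E^u\leq p$. Reversing time shows in the same way that at most $k-p$ eigenvalues have modulus $<e^{\lambda n}$.
\end{proof}

\subsection{The capacity estimate}
Fix a smooth function $\vartheta\colon\R\to[0,1]$ which equals $0$ on $(-\infty,1/2]$ and $1$ on $[1,\infty)$.

\begin{proposition}\label{prop:cap}
For every $A\geq1$, we have $\Capa_{\beta_n}(B_n^\lambda(A))\preceq d^ne^{-\kappa_\lambda n}$.
\end{proposition}

\begin{proof}
Put
\[
\Gamma:=\sup_A\ \limsup_{n\to\infty}\frac1n\log\Big(d^{-n}\Capa_{\beta_n}(B_n^\lambda(A))\Big).
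\]
By \eqref{eq:mixed}, $\Gamma\leq0$. Suppose that $\Gamma>-\kappa_\lambda$. Fix $A\geq1$ and $0<\vep<1/2$, and let $m:=\lfloor(1-\vep)n\rfloor$. By Lemma~\ref{lem:tame}, the function
\[
\chi:=\prod_{i=0}^m\vartheta(n^A\tau_i)
\]
is controlled by an $m$-tame form $\Theta$. It equals $1$ on $B_n^\lambda(A)$, and for large $n$ it vanishes outside $B_m^\lambda(A+1)$. Let
\[
S^-:=\sum_{-s_n\leq i\leq-s_m}\omega_i,\qquad S^+:=\sum_{t_m\leq i\leq t_n}\omega_i,
\]
so that $\beta_n\leq\Theta+S^-+S^+$. Lemma~\ref{lem:cln}(1), applied to $\chi^{k+1}$ and to a constant multiple of $\Theta+S^-+S^+$, gives
\[
\Capa_{\beta_n}(B_n^\lambda(A))\leq C\sum_{q+q'\leq k}J_{q,q'},\qquad J_{q,q'}:=\int_X\chi^{2k+2}(S^+)^q\wedge(S^-)^{q'}\wedge\Theta^{k-q-q'}.
\]

Suppose first that $(q,q')\ne(p,k-p)$. Then $q<p$ or $q'<k-p$. Since $\Theta\geq\omega_{t_m}$, Lemma~\ref{lem:cln}(2) applies to $S^+$ after transport by $f^{t_m}$. Since $\Theta\geq\omega_{-s_m}$, the same lemma for $f^{-1}$ then applies to $S^-$. This yields
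\[
J_{q,q'}\preceq\Big(\max_{i\leq q}d_i\Big)^{t_n-t_m}\Big(\max_{i\geq k-q'}d_i\Big)^{s_n-s_m}\int_X\chi^2\Theta^k .
\]
Both $a(t_n-t_m)$ and $b(s_n-s_m)$ equal $\kappa(n-m)+O(1)$. By (F1) and \eqref{eq:cap},
\[
J_{q,q'}\preceq d^{n-m}e^{-\kappa(n-m)}\Capa_{\beta_m}(B_m^\lambda(A+1)).
\]

The remaining term does not contain $\Theta$, so it is a volume. We have $S^+\leq e^{C(n-m)}\omega_{t_m}$ and $S^-\leq e^{C(n-m)}\omega_{-s_m}$. Moreover, $\tau_m\geq n^{-A}/2$ on the support of $\chi$. Hence
\begin{align*}
J_{p,k-p}&\leq e^{C(n-m)}\int_X\chi\,\omega_{t_m}^p\wedge\omega_{-s_m}^{k-p}\\
&\leq2n^Ae^{C(n-m)}\,e^{2\lambda(pt_m-(k-p)s_m)}\int_X\tau_m\,(\omega_m^-+\omega_m^+)^k .
\end{align*}
The last integrand equals $\sum_{q\ne p}\binom kq(\omega_m^-)^{k-q}\wedge(\omega_m^+)^q$. Lemma~\ref{lem:mixed} applies to each of its monomials, and gives $J_{p,k-p}\preceq e^{C(n-m)}d^me^{-\kappa_\lambda m}$.

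Altogether, with $C$ independent of $A$ and $\vep$,
\[
\Gamma\leq\max\{(1-\vep)\Gamma-\vep\kappa,\ -\kappa_\lambda+C\vep\}.
\]
Since $\Gamma>-\kappa_\lambda\geq-\kappa$, both terms on the right are smaller than $\Gamma$ for small $\vep$. This is a contradiction.
\end{proof}

\section{Proof of the main theorems}\label{sec:main}

Define $F_n:=(f^{-s_n},f^{t_n})\colon X\to Z$. Then $F_n^{-1}(\Delta)=\Fix(f^n)$, and $F_n^*\Omega\leq\beta_n$ for $n\geq1$. We take $n$ large and put
\[
r:=e^{-n^2},\qquad V_n:=\{\rho\circ F_n<r^2\},\qquad \nu_n:=F_n^*\Delta_r .
\]
The map $F_n$ lifts to a holomorphic map from a modification of $X$ to $\hZ$. So $\nu_n$, defined outside $\Fix(f^n)$, is an integrable form. We view it as a signed measure carried by $V_n$.

The first two derivatives of $f^i$ for $|i|\leq2n$, and the first derivatives of $\tau_m$ for $m\leq n$, are bounded by $e^{Cn}$. Such factors are negligible compared with any negative power of $r$. Tangent vectors at nearby points are compared in a common chart.

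\subsection{Almost periodic points}

\begin{lemma}\label{lem:mass}
If $W$ is open and closed in $V_n$, then $\#(P_n\cap W)+|\nu_n|(W)\leq C\int_WF_n^*\Omega_r^k$.
\end{lemma}

\begin{proof}
For $r'<r$, the restriction of $(u_{r'}-u_r)\circ F_n$ to $W$ has compact support. By Stokes' theorem,
\[
\int_WF_n^*(\Omega_r+\Omega_{r'})^k=2^k\int_WF_n^*\Omega_r^k .
\]
Let $r'\to0$. Fatou's lemma and \eqref{eq:thom} give the bound for $|\nu_n|(W)$.

Near a point $z\in P_n$, the functions $u_{r'}\circ F_n$ decrease to $u\circ F_n$, which equals $\log|f^n(y)-y|+O(1)$ and has an isolated singularity. By Demailly's monotone convergence and comparison theorems \cite[Chapter~III]{Dem12}, the measures $F_n^*\Omega_{r'}^k$ converge near $z$. The limit has the same mass at $z$ as $(dd^c\log|f^n(y)-y|)^k$, namely the multiplicity of $z$. This gives the bound for $\#(P_n\cap W)$.
\end{proof}

In particular, by \eqref{eq:mixed},
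\begin{equation}\label{eq:total}
\#P_n+|\nu_n|(X)\preceq d^n .
\end{equation}
The next lemma uses almost periodicity to apply Proposition~\ref{prop:cap} at every time of the orbit.

\begin{lemma}\label{lem:shift}
Let $K^\lambda_n:=V_n\cap\bigcup_{0\leq j<n}f^{-j}(B_n^\lambda(3))$. Then $\int_{K_n^\lambda}F_n^*\Omega_r^k\preceq d^ne^{-\kappa_\lambda n}$.
\end{lemma}

\begin{proof}
Fix $0\leq j<n$ and write $s:=s_n$, $t:=t_n$. After transport by $f^j$, we must bound the integral over $K:=f^j(V_n)\cap B_n^\lambda(3)$ of the $k$-th power of
\[
(F_n\circ f^{-j})^*\Omega_r=\omega_{-s-j}+\omega_{t-j}+dd^cg,\qquad |g|\leq Cn^2 .
\]
Here $\omega_{t-j}\leq\beta_n$. The point is to dominate $\omega_{-s-j}$ near $K$.

On $f^j(V_n)$ we have $\rho\circ F_n\leq e^{Cn}r^2\leq r$. By \eqref{eq:rho}, the function $\psi:=\log(1+r^{-1}\rho\circ F_n)$ is $n$-tame. Multiply $\prod_{i\leq n}\vartheta(n^3\tau_i)$ by a fixed cut-off function of $\psi$. We get an $n$-tame function $\chi$, with values in $[0,1]$, which equals $1$ on $K$ and vanishes outside
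\[
K':=\{\rho\circ F_n\leq2r\}\cap B_n^\lambda(4).
\]
Choose an $n$-tame form $\Theta\geq\beta_n+dd^c\psi$ which controls $\chi$.

Let $v$ be a tangent vector at $y\in K'$, and let $v_i:=Df^i(v)$. By \eqref{eq:rho}, we have $|v|_\Theta^2\geq cr^{-1}|v_{-s}-v_t|^2$. Apply $Df^{-j}$ at the points $f^{-s}(y)$ and $f^t(y)$, which are at distance $O(\sqrt r)$ from each other. This gives
\[
|v_{-s-j}|\leq C|v_{t-j}|+e^{Cn}\big(|v_{-s}-v_t|+\sqrt r\,|v_t|\big)\leq C|v|_\Theta .
\]
Thus $\Theta':=\Theta+\omega_{-s-j}$ satisfies $\Theta'\leq C\Theta$ on $K'$. By \eqref{eq:cap} and Lemma~\ref{lem:cln}(1),
\[
\int_K(F_n\circ f^{-j})^*\Omega_r^k\preceq\Capa_{\Theta'}(K)\preceq\int_{K'}\Theta'^k\preceq\int_{K'}\Theta^k\preceq\Capa_{\beta_n}(B_n^\lambda(4)),
\]
uniformly in $j$. Apply Proposition~\ref{prop:cap} and sum over $j$.
\end{proof}

Let $\mathbb B(z,R)$ denote a metric ball. Call $z\in SP_n^p$ \emph{regular} if it is the only fixed point of $f^n$ in $\mathbb B(z,3\sqrt r)$, and if
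\[
V_z:=V_n\cap\mathbb B(z,3\sqrt r)\subset\mathbb B(z,\sqrt r).
\]
There are finitely many regular points. The sets $V_z$ are pairwise disjoint, and they are open and closed in $V_n$. Let $W_n$ be the complement of their union in $V_n$.

\begin{lemma}\label{lem:closing}
For large $n$, we have $W_n\subset K_n^0$. Moreover, $\nu_n(V_z)=1$ for every regular point $z$.
\end{lemma}

\begin{proof}
Take $\lambda=0$ and $x\in V_n\setminus K_n^0$. The distance from $x$ to $f^n(x)$ is at most $e^{Cn}r$. We claim that, for a large constant $C_1$,
\begin{equation}\label{eq:inv}
|D_xf^n(v)-v|\geq e^{-C_1n}|v|\qquad\text{for all }v\in T_xX .
\end{equation}
Suppose that this fails for some $v$. Applying $Df^i$ at $x$ and at $f^n(x)$, for $|i|\leq n$, we get
\[
\big||v_{i+n}|-|v_i|\big|\leq e^{Cn}(e^{-C_1n}+r)|v|\leq|v_i|/2 .
\]
Choose $0\leq j<n$ with $|v_j|$ maximal. Then $|v_i|\leq2|v_j|$ for $-n\leq i<2n$. This contradicts Lemma~\ref{lem:window}(1) at $f^j(x)$, and proves \eqref{eq:inv}.

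Let $g(y):=f^n(y)-y$, in a chart around $x$. For a large constant $C_2$, we have $\|Dg-D_xg\|\leq e^{-C_1n}/2$ on $\mathbb B(x,e^{-C_2n})$. By \eqref{eq:inv} and the contraction principle, $g$ has a unique zero $z$ in this ball, and $|y-z|\leq Ce^{C_1n}|g(y)|$ there. Hence every point of $V_n$ in this ball, including $x$, is within distance $e^{Cn}r$ of $z$. Since the orbit $x,\dots,f^{n-1}(x)$ avoids $B_n^0(3)$, the orbit of $z$ avoids $B_n^0(2)$. By Lemma~\ref{lem:index}, $z\in SP_n^p$. So $z$ is regular and $x\in V_z$.

At a regular point $z$, the map $F_n$ is transverse to $\Delta$. It therefore lifts to the blow-up of $V_z$ at $z$. The pull-back of $E$ is the exceptional divisor, which is mapped isomorphically onto a fibre of $E\to\Delta$. Now $\Delta_r=([E]+dd^c(u_r-u))\wedge\eta$, and $(u_r-u)\circ F_n$ has compact support in $V_z$. By Stokes' theorem, $\nu_n(V_z)$ is the integral of $\eta$ over that fibre, which is $1$.
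\end{proof}

Lemmas~\ref{lem:mass}, \ref{lem:shift} and~\ref{lem:closing} give
\begin{equation}\label{eq:bad}
\#(P_n\cap W_n)+|\nu_n|(W_n)\preceq d^ne^{-\kappa n}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:mult}]
By \eqref{eq:bad}, it suffices to count regular points. Let $\lambda$ be $\sigma a/2$ or $-\sigma b/2$, so that $\kappa_\lambda=(1-\sigma)\kappa$. Suppose that a regular point $z$ fails the conclusion of Lemma~\ref{lem:index}. Then its orbit meets $B_n^\lambda(2)$. Since $V_z\subset\mathbb B(z,\sqrt r)$, it follows that $V_z\subset K_n^\lambda$. By Lemmas~\ref{lem:mass} and~\ref{lem:shift}, the number of such points is $\preceq d^ne^{-(1-\sigma)\kappa n}$. The two values of $\lambda$ together give the theorem.
\end{proof}

\subsection{Equidistribution}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $\gamma$ is constant on $[2,\infty)$, we may assume that $\alpha\leq2$. We use the standard interpolation inequality obtained by smoothing at the scale $e^{-\kappa n/2}$. It says that, for linear forms $\mathcal L_n$,
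\begin{equation}\label{eq:interp}
\left.\begin{aligned}|\mathcal L_n\varphi|&\preceq d^n\|\varphi\|_{C^0}\\ |\mathcal L_n\varphi|&\preceq d^ne^{-\kappa n}\|\varphi\|_{C^2}\end{aligned}\ \right\}\quad\Longrightarrow\quad|\mathcal L_n\varphi|\preceq d^ne^{-\alpha\kappa n/2}\|\varphi\|_{C^\alpha}.
\end{equation}
For a real $(k,k)$-class $\zeta$ on $Z$, put
\[
\Lambda_n(\zeta):=\int_X\varphi\,F_n^*H_\zeta .
\]
By \eqref{eq:mixed}, $|\Lambda_n(\zeta)|\preceq d^n\|\zeta\|\|\varphi\|_{C^0}$.

\smallskip
\noindent\emph{Step 1: comparison with a smooth measure.} Let $\varphi$ be of class $C^2$. The set $Q_n$ contains the regular points, which have multiplicity one, and its other points lie in $W_n$. By Lemma~\ref{lem:closing}, \eqref{eq:total} and \eqref{eq:bad},
\[
\Big|\sum_{z\in Q_n}\varphi(z)-\int\varphi\,d\nu_n\Big|\preceq d^ne^{-\kappa n}\|\varphi\|_{C^0}+d^n\sqrt r\,\|\varphi\|_{C^1}.
\]
Next, use \eqref{eq:thom} and integrate by parts on a modification of $X$. The Fatou bound and \eqref{eq:mixed} give
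\begin{align*}
\Big|\int\varphi\,d\nu_n-\Lambda_n(\{\Delta\})\Big|&=\Big|\int dd^c\varphi\wedge F_n^*U_r\Big|\\
&\leq Cn^2\|\varphi\|_{C^2}\int\omega\wedge F_n^*\Omega^{k-1}\preceq d^ne^{-\kappa n}\|\varphi\|_{C^2}.
\end{align*}
From now on, let $\|\varphi\|_{C^\alpha}\leq1$. By \eqref{eq:total} and \eqref{eq:interp},
\begin{equation}\label{eq:step1}
\Big|\sum_{z\in Q_n}\varphi(z)-\Lambda_n(\{\Delta\})\Big|\preceq d^ne^{-\alpha\kappa n/2}.
\end{equation}

\noindent\emph{Step 2: convergence of the smooth measures.} We have $F_{n+1}=G_n\circ F_n$, where $G_n$ is either $f^{-1}\times\id$ or $\id\times f$. By the $dd^c$-lemma,
\[
G_n^*H_\zeta-H_{G_n^*\zeta}=dd^cU',\qquad \pm U'\leq C\|\zeta\|\,\Omega^{k-1}.
\]
Integration by parts, \eqref{eq:mixed} and \eqref{eq:interp} give
\begin{equation}\label{eq:step2}
|\Lambda_{n+1}(\zeta)-\Lambda_n(G_n^*\zeta)|\preceq\|\zeta\|\,d^ne^{-\alpha\kappa n/2}.
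\end{equation}
Let $\xi_m:=(\id\times f^m)^*\{\Delta\}$, the class of $\{x=f^m(y)\}$. For both choices of $G_n$, we have $G_n^*\xi_m=\xi_{m+1}$. By Theorem~\ref{thm:simple} and the K\"unneth formula,
\[
\xi_m=d^m\xi+\xi_m',\qquad \|\xi'_m\|\preceq(d\delta)^{m/2},
\]
where $\xi:=\lim d^{-m}\xi_m$. It follows that $G_n^*\xi=d\,\xi$ and $G_n^*\xi'_m=\xi'_{m+1}$.

By \eqref{eq:step2}, the sequence $d^{-n}\Lambda_n(\xi)$ converges to a limit $\ell(\varphi)$, with error $\preceq e^{-\alpha\kappa n/2}$. For the other component,
\[
\Lambda_n(\xi'_0)=\Lambda_0(\xi'_n)+\sum_{m=0}^{n-1}\big(\Lambda_{m+1}(\xi'_{n-m-1})-\Lambda_m(\xi'_{n-m})\big).
\]
Using \eqref{eq:step2} again, we get
\[
|\Lambda_n(\xi'_0)|\preceq\max\{\sqrt{d\delta},\,de^{-\alpha\kappa/2}\}^n=d^ne^{-\gamma(\alpha)n}.
\]
Since $\{\Delta\}=\xi+\xi'_0$, these bounds and \eqref{eq:step1} prove \eqref{eq:main} with $\ell(\varphi)$ in place of $\int\varphi\,d\mu$.

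Finally, the action on cohomology is simple by Theorem~\ref{thm:simple}. Under this condition, Luo--Zhou \cite[Theorem~1.2]{LZ26a} prove that $d^{-n}\sum_{z\in P_n}\varphi(z)\to\int\varphi\,d\mu$ for continuous $\varphi$. Hence $\ell(\varphi)=\int\varphi\,d\mu$. The formula for $\#Q_n$ is the case $\varphi=1$, $\alpha=2$.
\end{proof}

\section{Optimality of the exponent}\label{sec:sharp}

We prove the claims of Remark~\ref{rmk:sharp}. Let $M\in\mathrm{SL}_k(\Z)$ be diagonalizable, with real eigenvalues
\[
\lambda_1\geq\dots\geq\lambda_p>1>\lambda_{p+1}\geq\dots\geq\lambda_k>0 .
\]
It defines an automorphism $f$ of $X=(\C/\Z[i])^k$. We have $d_q=(\lambda_1\cdots\lambda_q)^2$, so $a=2\log\lambda_p$ and $b=-2\log\lambda_{p+1}$. The measure $\mu$ is the Haar measure. The numbers $\sqrt{dd_{p\pm1}}$ are eigenvalues of $f^*$ on $H^{p,p\pm1}$, so the bound in Theorem~\ref{thm:simple} is attained.

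\begin{proposition}
For this map and $Q_n=P_n$, the estimate \eqref{eq:main} fails, for small $\vep$, if $\gamma(\alpha)$ is replaced by any number larger than $\frac12\min\{\alpha k^{-1}\log d,\,a,\,b\}$.
\end{proposition}

\begin{proof}
We have
\[
d^{-n}\#P_n=\prod_{l\leq p}(1-\lambda_l^{-n})^2\prod_{l>p}(1-\lambda_l^n)^2\leq1-e^{-n\min\{a,b\}/2}.
\]
So the error for $\varphi=1$ is at least $e^{-n\min\{a,b\}/2}$.

Next, $X$ contains at least $2d^n$ disjoint balls of radius $R:=cd^{-n/(2k)}$, and at least $d^n$ of them miss $P_n$. Place a rescaled standard bump function of height $R^\alpha$ in the middle half of each of the latter. Their sum $\varphi$ has bounded $C^\alpha$ norm and vanishes on $P_n$, while $\int\varphi\,d\mu\geq cR^\alpha$.
\end{proof}

Suppose that $\lambda_1=\lambda_p$ and $\lambda_{p+1}=\lambda_k$. Then $\log d=pa=(k-p)b$, so $\kappa=k^{-1}\log d$. In this case the number in the proposition is exactly $\gamma(\alpha)$. For $k=2p$, this happens when $M$ is the direct sum of $p$ copies of $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$.

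For arbitrary $k$ and $p$, take a totally real number field of degree $k$. Let $M$ be multiplication by a totally positive unit on its ring of integers. By Dirichlet's unit theorem, for every large $N$ we can choose the unit so that $\log\lambda_l=N/p+O(1)$ for $l\leq p$, and $\log\lambda_l=-N/(k-p)+O(1)$ for $l>p$. Then $k\kappa/\log d\to1$ as $N\to\infty$. Hence $\gamma(\alpha)$ cannot be multiplied by any constant larger than $1$.

\end{document}
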